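\documentclass[paper=a4,fontsize=10pt,abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\miniheading}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\ell^{O(1)}}
\DeclareMathOperator{\Aut}{Aut}

\title{Motion and Vertex Individualization in\\
Primitive Coherent Configurations of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two results on fixing and individualizing vertices in a
primitive coherent configuration on $n$ vertices.
\begin{enumerate}
\item Babai conjectured that, with explicit exceptions, every
nontrivial automorphism moves $\Omega(n)$ vertices. We prove the bound
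$n/(\log n)^{O(1)}$ with no restriction on the rank. The only
exceptions are Eberhard's Cameron sandwiches. In fact no automorphism
is needed: outside these exceptions, color refinement either ends in a
discrete coloring or leaves at least $n/(\log n)^{O(1)}$ vertices in
non-singleton classes, whatever coloring it starts from.
\item If the largest valency is $n-\rho$, then individualizing
$O((n/\rho)\log^2 n)$ vertices lets color refinement reach a discrete
coloring.
\end{enumerate}
The proofs are elementary and use no group theory.
\end{abstract}

\section{Introduction}

A (homogeneous) \emph{coherent configuration} $X=(V,c)$ gives a color
$c(x,y)$ to each ordered pair of vertices, subject to three
conditions. The pairs $(x,x)$ form one color. The color $c(x,y)$
determines $c(y,x)$. For all colors $i,j$, the number of $z$ with
$c(x,z)=i$ and $c(z,y)=j$ depends only on $c(x,y)$. The \emph{rank} is
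the number of colors, and the \emph{valency} of a color is its
out-degree. We call $X$ \emph{primitive}, or a \emph{PCC}, if every
non-diagonal color is a strongly connected digraph. Primitive
permutation groups and primitive distance-regular graphs give rise to
PCCs. In isomorphism testing, PCCs are the case in which the
Weisfeiler-Leman procedure finds neither a vertex coloring nor a block
system to recurse on~\cite{Bab16,SW}.

A partition of $V$ is a \emph{stable coloring} if, for every color $j$
and every class $K$, the number of $z\in K$ with $c(x,z)=j$ depends
only on the class of~$x$. These are the partitions at which color
refinement stops. A vertex is \emph{unresolved} if its class is not a
singleton, and the coloring is \emph{discrete} if no vertex is
unresolved. A \emph{fixing set} is a set of vertices whose pointwise
stabilizer in $\Aut(X)$ is trivial. The \emph{motion} of $X$ is the
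least number of vertices moved by a nontrivial automorphism.

Among the problems studied for graphs by Arvind, Fuhlbr\"uck,
K\"obler, Kuhnert and Rattan~\cite{AFKKR} are the following two.

\begin{problem}[$(n-k)$-\textsc{Rigid} and $(n-k)$-\textsc{Discrete}]
\mbox{}\\
\emph{Input:} A structure $X$ on $n$ vertices and an integer $k$.\\
\emph{Question:} Is there a fixing set of size $n-k$? Is there a set
of size $n-k$ whose individualization leads to a discrete stable
coloring?
\end{problem}

Their algorithm for the first problem rests on the classical fact that
a primitive group other than $A_n$ and $S_n$ has no nontrivial element
of very small support. It is a long-standing question whether such
facts follow from regularity alone, with no symmetry assumed. This is
the question we address.

\miniheading{Motion.}
Using the classification of finite simple groups, Liebeck and
Saxl~\cite{LS} described the primitive groups in which a nontrivial
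element moves fewer than $n/3$ points. Babai conjectured a
combinatorial analogue: every PCC has motion $\Omega(n)$, unless it is
one of the Cameron schemes, which are built from Johnson schemes
(see~\cite{Bab18,Kiv4}). Eberhard~\cite{Ebe} showed that the list of
exceptions has to be enlarged as follows. Call $X$ a \emph{Cameron
sandwich} if its vertices can be identified with the $r$-tuples of
$k$-subsets of an $m$-set so that the sequence
\[ (|u_1\cap v_1|,\dots,|u_r\cap v_r|) \]
determines $c(u,v)$, and $c(u,v)$ determines this sequence up to
order. In a Cameron sandwich, a transposition in one coordinate is an
automorphism that moves at most $2kn/m$ vertices.

The published results give linear motion, with the expected
exceptions, for rank~$3$ (Babai~\cite{Bab14}), for rank~$4$
(Kivva~\cite{Kiv4}), and for distance-regular graphs of bounded
diameter (Kivva~\cite{KivJH}). The closest result to ours is by Pyber
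and Skresanov~\cite{PS}, who obtain $\Omega(n/\log^6 n)$ for
distance-regular graphs. For general PCCs, Babai's work~\cite{Bab81}
gives $\Omega(\sqrt n)$, and we know of no published bound of the form
$n^{1-o(1)}$.

Let $\Delta$ be the largest diameter of a non-diagonal color, let
$\log$ be the binary logarithm, and put
\[ \ell=1+\min\{\Delta,\log n\}. \]
We show that, for an absolute constant $C$, \emph{every PCC that is
not a Cameron sandwich has motion greater than $n/\ell^C$}; see
Section~\ref{sec:fixed}. This proves the corrected conjecture up to a
polylogarithmic factor for all PCCs, and up to a constant factor when
$\Delta$ is bounded. We do not obtain a linear bound for
unbounded~$\Delta$, and we do not optimize~$C$.

\miniheading{Color refinement and individualization.}
The bound on motion is a special case of a statement about color
refinement: in such a PCC, \emph{every stable coloring is either
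discrete or has more than $n/\ell^C$ unresolved vertices}. This is our
main result; see Theorem~\ref{th:main}.

Babai~\cite{Bab81} showed that individualizing $\widetilde O(n^{1/2})$
vertices makes any PCC of rank at least~$3$ discrete. Sun and
Wilmes~\cite{SW} lowered this to $\widetilde O(n^{1/3})$, with explicit
exceptions. If the largest valency is $n-\rho$, Babai's method also
gives the bound $O((n/\rho)\Delta\log n)$. In
Section~\ref{sec:indiv} we replace $\Delta$ by $\ell$. For instance,
$O(\log^2 n)$ vertices suffice whenever no valency exceeds $0.99n$. We
do not prove a polylogarithmic bound for all PCCs other than Cameron
sandwiches.

\miniheading{Methods.}
We compare each color with a random walk on a ball of slowly growing
volume. This takes the place of the diameter bounds used
in~\cite{Bab81,PS}. Choosing such a ball by pigeonhole, and bounding
eigenvalues by a total variation contraction, are standard devices.
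We then find large cliques in the graph of non-dominant colors, an
idea we take from Sun and Wilmes~\cite{SW}, in the tradition of
Metsch~\cite{Met}. These cliques turn out to be the points of the
underlying $m$-sets.

\section{The number of individualized vertices}\label{sec:indiv}

In this section we prove the following bound. Its proof contains the
main tool for Section~\ref{sec:main}.

\begin{theorem}\label{th:split}
A PCC with largest valency $n-\rho$ has a set of
$O((n/\rho)\,\ell\log n)$ vertices whose individualization leads to a
discrete stable coloring.
\end{theorem}

We first fix some notation. A \emph{relation} $A$ is a union of
colors, and $A(x)=\{y\mid (x,y)\in A\}$. A function on $V\times V$ is
\emph{invariant} if it depends only on the color. Invariant matrices
are closed under products and transposition. A \emph{walk} is an
invariant stochastic matrix $P$; it is then doubly stochastic. We write
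\[ P(x,U)=\sum_{y\in U}P(x,y),\qquad
   \tau_P(x,y)=\tfrac12\sum_z|P(x,z)-P(y,z)|. \]
The function $\tau_P$ is an invariant pseudometric. \emph{Coherence}
will refer to this fact: if $c(x,y)=c(x',y')$, there is a bijection
$z\mapsto z'$ of $V$ with $c(x,z)=c(x',z')$ and $c(y,z)=c(y',z')$.
By primitivity, a relation that is an equivalence relation is either
the identity or $V\times V$.

Given a stable coloring, let $F$ be the set of unresolved vertices.
An \emph{unresolved pair} consists of two distinct vertices in the
same class. For an unresolved pair $(x,y)$, stability gives:
\begin{itemize}
\item[(S1)] If $c(x,v)\ne c(y,v)$, then $v\in F$.
\item[(S2)] For each walk $P$, the vector $P(x,\cdot)-P(y,\cdot)$ sums
to zero on every class.
\end{itemize}

\begin{lemma}\label{lem:ball}
Let $J$ be a reflexive symmetric relation and $0<\zeta\le1/2$. There
is a symmetric walk $Q$ that has $\tau_Q(x,y)\le\zeta$ for all
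$(x,y)\in J$ and is supported on pairs at $J$-distance at most
$\ell/\zeta$.
\end{lemma}

\begin{proof}
If $J$ is the identity, take $Q=I$. Otherwise $J$ has diameter at most
$\Delta$, and if $\Delta\le\log n$ we take $Q$ uniform on $V$. In the
remaining case let $b(t)$ be the size of a $J$-ball of radius~$t$,
which does not depend on the center. Some $t$ with
$1\le t\le\lceil\ln n/\zeta\rceil\le\ell/\zeta$ has
$b(t-1)\ge(1-\zeta)b(t)$, since otherwise a ball would have more than
$n$ vertices. Let $Q(x,\cdot)$ be uniform on the ball of radius $t$
around~$x$. For $(x,y)\in J$, the balls around $x$ and $y$ both contain
the ball of radius $t-1$ around~$x$.
\end{proof}

\begin{lemma}\label{lem:key}
For every non-discrete stable coloring and every relation $A$ of
valency $k$, there is an unresolved pair $(x,y)$ with
$|A(x)\setminus A(y)|\ge k(1-k/n)/(4\ell)$.
\end{lemma}

\begin{proof}
Let $J$ consist of the diagonal and all colors of unresolved pairs.
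Take $Q$ from Lemma~\ref{lem:ball} with $\zeta=1/2$. We first show
that every eigenvalue $\theta$ of $Q$ on $\mathbf 1^\perp$ has
$|\theta|\le1/2$.

The projection $E$ onto the $\theta$-eigenspace in $\mathbf 1^\perp$
is invariant. So the pairs $(x,y)$ for which columns $x$ and $y$ of $E$
agree form a relation, and it is an equivalence relation. It is not
$V\times V$, because $E\ne0$ and $E\mathbf 1=0$. Hence the columns of
$E$ are distinct, and some $\theta$-eigenvector $f$ is not constant on
the classes. Choose an unresolved pair $(x,y)$ that maximizes
$\omega=f(x)-f(y)>0$. Then
\[ |\theta|\,\omega=\Bigl|\sum_z\bigl(Q(x,z)-Q(y,z)\bigr)f(z)\Bigr|
   \le\tau_Q(x,y)\,\omega\le\omega/2, \]
by (S2) and because $f$ varies by at most $\omega$ on each class.

Consequently $\sum_{x\in U,\,y\notin U}Q(x,y)\ge\frac12|U|(1-|U|/n)$
for all $U\subseteq V$. Summing this over the $n$ sets
$U=\{x\mid v\in A(x)\}$, $v\in V$, gives
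\[ \frac1n\sum_{x,y}Q(x,y)\,|A(x)\setminus A(y)|\ge\tfrac12k(1-k/n). \]
Now $|A(x)\setminus A(y)|$ is an invariant pseudometric, and $Q$ is
supported on $J$-distance at most $2\ell$. So the left side is at most
$2\ell$ times the maximum of this pseudometric over unresolved pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:split}]
There is a relation $A$ whose valency $k$ has $k(1-k/n)\ge3\rho/16$.
Indeed, if some color has valency at least $n/2$, take its complement.
Otherwise add up colors until the valency lies in $[n/4,3n/4]$. By
Lemma~\ref{lem:key}, every non-discrete stable coloring has an
unresolved pair with
\begin{equation}\label{eq:wide}
|A(x)\setminus A(y)|\ge\rho/(22\ell).
\end{equation}
With positive probability, $\lceil44\ell(n/\rho)\ln n\rceil$ random
vertices meet every set $A(x)\setminus A(y)$ of this size. If we
individualize them, then by (S1) no unresolved pair
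satisfies~\eqref{eq:wide}. So the stable coloring is discrete.
\end{proof}

\section{The number of unresolved vertices}\label{sec:main}

In this section we prove the main result.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that the following holds. If a
PCC $X$ has a non-discrete stable coloring with at most $n/\ell^C$
unresolved vertices, then $X$ is a Cameron sandwich.
\end{theorem}

The proof takes up the rest of the section. Fix such a coloring and
put $\delta=\ell^{-C}$, so that $|F|\le\delta n$. The letter $\eps$
stands for a nonnegative quantity that is at most
$\delta^{\Omega(1)}\poly$, and it may change from one occurrence to the
next. All implied constants are absolute and independent of~$C$. As
$\ell\ge2$, they can be absorbed into powers of~$\ell$. Thus
$\eps\,\poly$ is again an $\eps$, and it is smaller than any given
positive constant once $C$ is large. We use this a bounded number of
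times.

Let $n-\rho$ be the largest valency and $p=\rho/n$. By (S1)
and~\eqref{eq:wide} we have $p\le22\ell\delta$, so $p\le\eps$. The
color of valency $n-\rho$ is therefore unique and symmetric. Two
vertices are \emph{far} if they have this color and \emph{adjacent}
otherwise. Let $R$ be the adjacency relation. It includes the diagonal
and has valency~$\rho$. Cliques are cliques of~$R$. For numbers,
$a\approx b$ means $|a-b|\le\eps\rho$. For sets, it means that the
symmetric difference has size at most $\eps\rho$.

For every walk $P$,
\begin{equation}\label{eq:far}
P(x,R(v))\le2p\qquad\text{if $x$ and $v$ are far.}
\end{equation}
Indeed, the left side is invariant, its sum over all $v$ is $\rho$, and
at least $n/2$ vertices are far from~$x$. In particular, far vertices
have at most $\mu=2p\rho$ common neighbors. A vertex outside a maximal
clique is far from some member of it, so
\begin{equation}\label{eq:clique}
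|R(v)\cap K|\le\mu\qquad\text{if $K$ is a maximal clique and $v\notin K$.}
\end{equation}
Hence distinct maximal cliques share at most $\mu$ vertices.

\subsection{Large cliques}

Put $\eta=1/(2048\,\ell^3)$. We first show that large common
neighborhoods are almost always close to cliques.

\begin{claim}\label{cl:near}
For every $x$, all but $\eps\rho$ vertices $z\in R(x)$ have the
following property. If $Z=R(x)\cap R(z)$ has size at least
$\eta\rho/4$, then $Z\approx K$ for a maximal clique $K$ containing $x$
and~$z$.
\end{claim}

\begin{proof}
There are at most $\rho^2\mu=2p\rho^3$ triples $(z,v,w)\in R(x)^3$ in
which $v$ and $w$ are far and both adjacent to~$z$. So for all but
$2\sqrt p\,\rho$ choices of $z$, the set $Z$ contains at most
$\sqrt p\,\rho^2$ ordered far pairs. Suppose also that
$|Z|\ge\eta\rho/4$. Let $Z_0$ be the set of vertices of $Z$ that are
far from at most $|Z|/4$ vertices of~$Z$. Then
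$|Z\setminus Z_0|\le16\sqrt p\,\rho/\eta$. Any two vertices of $Z_0$
have at least $|Z|/2>\mu$ common neighbors, so they are adjacent.
Extend $Z_0\cup\{x,z\}$ to a maximal clique $K$. Then
$Z_0\subseteq K\subseteq Z$.
\end{proof}

We call the other vertices of $R(x)$ \emph{exceptional at~$x$}.

\begin{claim}\label{cl:seed}
There are an unresolved pair $(z,z')$ and a maximal clique $K$ with
$z\in K$, $z'\notin K$, $|K|\ge\eta\rho/3$ and
$K\approx R(z)\setminus R(z')\approx R(z)\cap F$.
\end{claim}

\begin{proof}
Let $P(u,\cdot)$ be uniform on $R(u)$, so that
$\tau_P(u,v)=|R(u)\setminus R(v)|/\rho$. By Lemma~\ref{lem:key} there
is an unresolved pair $(x,y)$ with $\tau_P(x,y)\ge t=1/(8\ell)$. Apply
Lemma~\ref{lem:ball} to $J=\{(u,v)\mid\tau_P(u,v)\le\eta\}$ and
$\zeta=t/4$ to get a walk~$Q$.

All entries of $PQ$ are at most $1/\rho$. So the total variation
distance between $PQ(u,\cdot)$ and $P(u,\cdot)$ equals
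$PQ(u,V\setminus R(u))$. This number does not depend on~$u$. Averaging
over $u$ shows that it is
\[ \frac1n\sum_{v,w}Q(v,w)\,\tau_P(v,w)\le\frac{\ell}{\zeta}\,\eta=\frac t8. \]
Hence $\tau_{PQ}(x,y)\ge3t/4$.

Call a class \emph{wide} if it contains a pair with $\tau_P>\eta$, and
let $U$ be the union of the wide classes. By (S2), the positive and
negative parts of $P(x,\cdot)-P(y,\cdot)$ have equal mass on each
class. On a class that is not wide, applying $Q$ brings them within
relative total variation distance~$\zeta$. Therefore
$\tau_{PQ}(x,y)\le\zeta+P(x,U)$, and so $|R(x)\cap U|\ge t\rho/2$.

The average of $|(R(z)\cap F)\setminus R(x)|$ over $z\in R(x)$ is at
most $|F|\mu/\rho\le2\delta\rho$. So we can choose $z\in R(x)\cap U$
that is not exceptional at $x$ and has
$|(R(z)\cap F)\setminus R(x)|\le\eps\rho$. As its class is wide, there
is $z'$ in this class with $\tau_P(z,z')>\eta/2$. By (S1),
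$R(z)\setminus R(z')\subseteq R(z)\cap F$. All but $\eps\rho$ vertices
of the latter set lie in $Z=R(x)\cap R(z)$. Hence
$|Z|\ge\eta\rho/4$, and $Z\approx K$ for a maximal clique $K\ni z$.

If $z'$ were in $K$, then $R(z)\setminus R(z')$ would be disjoint from
$K$ and have size at most $\eps\rho$. So $z'\notin K$.
By~\eqref{eq:clique}, all but $\mu$ vertices of $K$ lie in
$R(z)\setminus R(z')$, and the claim follows.
\end{proof}

Fix $z$, $z'$ and $K$, and put $s=|K|$ and $i=c(z,z')$. An \emph{atom}
is a maximal clique of size at least $s/2$.

\begin{claim}\label{cl:atoms}
Every atom has size $\approx s$. Every vertex lies in the same number
$d\le\poly$ of atoms, and distinct vertices lie in distinct sets of
atoms. The number of atoms containing both $x$ and $y$ is invariant,
and it is $d-1$ if $c(x,y)=i$.
\end{claim}

\begin{proof}
If $v\in K$ is not exceptional at $z$, then $R(z)\cap R(v)$ contains
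$K$ and is close to a maximal clique, which must be~$K$. So
$|R(z)\cap R(v)|\approx s$ for all but $\eps\rho$ vertices
$v\in R(z)\setminus R(z')$. By coherence the same holds for every pair
$(u,u')$ of color~$i$, and $|R(u)\setminus R(u')|\approx s$. Choose
such a vertex $v$ that is not exceptional at~$u$.
Claim~\ref{cl:near} gives an atom $K'\ni u,v$ of size $\approx s$. It
misses $u'$, which is far from $v$, so
$K'\approx R(u)\setminus R(u')$ by~\eqref{eq:clique}. For the same
reason, no other atom contains $u$ but not~$u'$.

As color $i$ is strongly connected, every atom is left by a pair of
color~$i$. So all atoms have size $\approx s$. Since
$|R(u')\setminus R(u)|\approx s$, at most one atom contains $u'$ but
not~$u$. Thus the number of atoms through a vertex does not increase
along color~$i$. It is therefore a constant $d$, and $u,u'$ share
exactly $d-1$ atoms. Any $d'$ atoms through $u$ cover at least
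$d's/2-d'^2\mu$ vertices of $R(u)$. This rules out
$d'=\lceil4\rho/s\rceil$, so $d\le\poly$.

Let $B(x)=\{v\in R(x)\mid|R(x)\cap R(v)|\ge3s/4\}$; this defines a
relation. The set $B(x)$ contains all atoms through $x$, and by
Claim~\ref{cl:near} it is $\approx$ their union. So
by~\eqref{eq:clique} the number of atoms containing both $x$ and $y$ is
the integer nearest to $|B(x)\cap R(y)|/s$, which is invariant.
Finally, sharing $d$ atoms is an equivalence relation that does not
contain color~$i$. By primitivity it is the identity.
\end{proof}

From now on we identify each vertex with the set of its $d$ atoms. We
write $V_a$ for the set of vertices containing the atom $a$, and
$S+a$ and $S-a$ for adding and removing an atom. The number $N$ of
atoms is at most $2dn/s$, so $pN\le\poly$. Since $|V_a\cap V_b|\le\mu$
for $a\ne b$, we have the following fact, which we use freely: given
$\poly$ atoms other than $a$, all but $\eps\rho$ vertices of $V_a$
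avoid them.

If $a\notin x$, then some $v\in V_a$ is far from $x$, and
$V_a\subseteq R(v)$. So \eqref{eq:far} gives, for every walk $P$,
\begin{equation}\label{eq:spread}
P(x,V_a)\le2p\qquad\text{if $a\notin x$.}
\end{equation}

Call an atom $a$ \emph{heavy} if $|V_a\cap F|\ge s/2$. If $(u,u')$ is
unresolved, then every atom of $u\setminus u'$ is heavy, by (S1)
and~\eqref{eq:clique}. In particular, each unresolved vertex contains a
heavy atom. There are at most $2d\delta n/s$ heavy atoms. Hence
\eqref{eq:spread} gives, for every walk $P$ and every vertex $x$,
\begin{equation}\label{eq:heavy}
P\bigl(x,\{v\mid v\setminus x\text{ contains a heavy atom}\}\bigr)
\le4d\delta\rho/s\le\eps.
\end{equation}

\begin{claim}\label{cl:disjoint}
Two vertices are far if and only if they are disjoint.
\end{claim}

\begin{proof}
Vertices that share an atom are adjacent. Conversely, let $A$ be a
color of disjoint pairs, of valency~$k$. If $(x,y)$ is unresolved, then
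each $v\in A(x)\setminus A(y)$ is unresolved and so contains a heavy
atom, which is not in~$x$. By~\eqref{eq:heavy},
$|A(x)\setminus A(y)|\le\eps k$. Lemma~\ref{lem:key} now gives
$1-k/n\le4\ell\eps<1/2$, so $A$ is the far color.
\end{proof}

\subsection{Exchanges}

An \emph{exchange} is a pair $(u,u')$ with $|u\cap u'|=d-1$. It
\emph{drops} the atom in $u\setminus u'$. Call a color \emph{good} if
it contains an unresolved pair $(u,u')$ in which $u$ has exactly one
heavy atom. Such a pair is an exchange, and $u'$ also has exactly one
heavy atom. So the union $G$ of the good colors is a symmetric relation
consisting of exchanges. Since $R(z)\cap F\approx K$, the only heavy
atom of $z$ is $K$, and color $i$ is good. Let $W$ be the walk with
$W(u,\cdot)$ uniform on $G(u)$.

The next claim carries information from $F$ to all pairs of vertices.

\begin{claim}\label{cl:keep}
Let $u,v$ be any vertices and let $u'\in G(u)$ be uniformly random. The
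probability that $u\cap v\subseteq u'$ and $c(u',v)\ne c(u,v)$ is at
most~$\eps$.
\end{claim}

\begin{proof}
Fix a good color $h$ and let $j=c(u,v)$. Consider all triples
$(u,u',v)$ with $c(u,u')=h$ and $c(u,v)=j$. Call a triple bad if
$|u'\cap v|\ge|u\cap v|$ and $c(u',v)\ne j$. Badness depends only on
the three colors. So the fraction of bad triples is the same whether we
fix the pair $(u,v)$ or the pair $(u,u')$.

Fix an unresolved pair $(u,u')$ of color $h$ in which $u$ has a single
heavy atom~$a$. Then $u'=u-a+a'$ with $a'$ heavy. If the triple is bad,
then $v\in F$ by (S1), so $v$ contains a heavy atom. If $a\in v$, then
also $a'\in v$. In either case $v\setminus u$ contains a heavy atom.
Now apply~\eqref{eq:heavy} to the uniform walk on color~$j$.
\end{proof}

For $a\in u$, let $g(u,a)$ be the number of $u'\in G(u)$ with
$a\notin u'$. Let $g'(u,v)$ be the number of $u'\in G(u)$ disjoint
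from~$v$. The function $g'$ is invariant, and
\begin{equation}\label{eq:g}
g(u,a)-d\le g'(u,v)\le g(u,a)\qquad\text{if }u\cap v=\{a\}.
\end{equation}

\begin{claim}\label{cl:active}
We have $g(u,a)\ge1/(4dp)$ for all $u$ and all $a\in u$.
\end{claim}

\begin{proof}
By~\eqref{eq:spread}, each good color $h$ has valency at least
$1/(2p)$. So some pair $(u,u')$ of color $h$ drops an atom $a$ with
$g(u,a)\ge1/(2dp)$. Choose $v$ with $u\cap v=\{a\}$ and
$u'\cap v=\emptyset$. By coherence and~\eqref{eq:g}, every pair
$(w,w')$ of color $h$ drops an atom $b$ with
$g(w,b)\ge1/(2dp)-d\ge1/(4dp)$. Thus each value $g(u,a)$ is either zero
or at least $1/(4dp)>d$. Call $(u,a)$ \emph{idle} in the first case. If
$u\cap v=\{a\}$, then $(u,a)$ is idle if and only if $g'(u,v)=0$.

By Claim~\ref{cl:seed} and~\eqref{eq:heavy}, all but $\eps\rho$
vertices $v$ of the atom $K$ are unresolved and have no other heavy
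atom. For these, $(v,K)$ is not idle. So among the vertices $v$ with
$|v\cap z|=1$ and $v\cap z'=\emptyset$, at most $\eps\rho$ have
$g'(v,z)=0$. By coherence this holds for every pair of color~$i$. Every
atom is dropped by such a pair, so every atom occurs in at most
$\eps\rho$ idle pairs. Their total number is at most $\eps\rho N<n$.

On the other hand, if one pair $(u,a)$ is idle, there is $v$ with
$|u\cap v|=1$ and $g'(u,v)=0$. The color $c(u,v)$ occurs at every
vertex, which gives at least $n$ idle pairs. So there are none.
\end{proof}

Since $|G(u)|\le dN$, a step of $W$ drops any given atom of the current
vertex with probability at least $\alpha=1/(4d^2pN)$, and
$1/\alpha\le\poly$. Put $T=\lceil\alpha^{-1}\ln(100d)\rceil$ and run
$T$ steps of $W$ from any vertex~$x$. With probability at least $0.99$,
every atom of $x$ is dropped at some time. By~\eqref{eq:spread}, a
dropped atom returns with probability at most $2pT\le\eps$. So the
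endpoint is disjoint from $x$ with probability at least $0.98$. By
Claim~\ref{cl:disjoint}, $W^T(x,\cdot)$ is constant on the vertices
disjoint from~$x$. We conclude:
\begin{itemize}
\item[(M1)] $W^T(x,\cdot)$ is within total variation distance $0.03$
of the uniform distribution.
\item[(M2)] For any set $Y$ of $\poly$ atoms, the vertices avoiding
$Y$ induce a connected subgraph of~$G$.
\end{itemize}
For (M2), note that by~\eqref{eq:spread} a walk of $T$ steps that
starts by avoiding $Y$ continues to avoid it with probability
$1-\eps$. So by (M1) each component has more than $n/2$ vertices.

\subsection{Lines}

Let $S$ be a set of $d-1$ atoms contained in some vertex. Its
\emph{link} is $\Lambda(S)=\{b\notin S\mid S+b\in V\}$. We aim to show
that the links are essentially the parts of a partition of the atoms.

\begin{claim}\label{cl:lines}
The relation ``$b=b'$ or $(S+b,S+b')\in G$'' is an equivalence relation
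on $\Lambda(S)$.
\end{claim}

\begin{proof}
For $u\supset S$ let $G_S(u)=\{u'\in G(u)\mid S\subset u'\}$. This set
has probability at least $\alpha$ under $W(u,\cdot)$. By
Claim~\ref{cl:keep}, for distinct $u,v\supset S$, all but an $\eps$
fraction of the $u'\in G_S(u)$ have $c(u',v)=c(u,v)$. In particular, if
$(u,v)\in G$, then $G_S(u)$ and $G_S(v)$ each contain all but an $\eps$
fraction of the other.

Now let $u,v,w\supset S$ be distinct with $(v,u),(u,w)\in G$. Then all
but an $\eps$ fraction of $G_S(v)$ lies in $G_S(w)$. So some
$v'\in G_S(v)\cap G_S(w)$ has $c(v',w)=c(v,w)$, and $(v,w)\in G$.
\end{proof}

A \emph{line} is a pair $(S,L)$ where $L$ is a class of this relation.
For $b\in v$, let $L(v,b)$ be the class of $b$ in $\Lambda(v-b)$. These
are the $d$ \emph{lines at~$v$}. Each has size $g(v,b)+1>1/(4dp)$. We
use two counts:
\begin{gather}
g'(v,x)=|L(v,b)|-|L(v,b)\cap x|\qquad\text{if }v\cap x=\{b\},
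\label{eq:one}\\
\sum_{b\in v}|L(v,b)\cap x|\ \text{ is the same for all disjoint $v$ and $x$.}
\label{eq:zero}
\end{gather}
The sum in~\eqref{eq:zero} counts the members of $G(v)$ that meet $x$,
so it is constant by Claim~\ref{cl:disjoint}.

\begin{claim}\label{cl:const}
For every line $(S,L)$, the number $|L\cap x|$ is positive and the same
for all vertices $x$ disjoint from~$S$.
\end{claim}

\begin{proof}
We proceed in three steps.

\smallskip\noindent\emph{Step 1: $\max\{|L\cap x|,1\}$ is constant.}
Let $x$ be disjoint from $S$ and let $x'\in G(x)$ be random. For
$b\in L\cap x$, the vertex $v=S+b$ has $v\cap x=\{b\}$ and $L(v,b)=L$.
If $b\in x'$ and $c(x',v)=c(x,v)$, then $v\cap x'=\{b\}$, and
$|L\cap x'|=|L\cap x|$ by~\eqref{eq:one}. If instead
$L\cap x\cap x'=\emptyset$, then both numbers are at most~$1$. Apply
Claim~\ref{cl:keep} to each $b\in L\cap x$, and \eqref{eq:spread} to
each atom of~$S$. With probability $1-\eps$, the vertex $x'$ is again
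disjoint from $S$ and gives the same value of
$\max\{|L\cap x|,1\}$. The same then holds after $T$ steps. By (M1),
the value at $x$ is shared by more than half of all vertices. So it
does not depend on~$x$.

Call the line \emph{thin} if this value is $1$. The claim holds for all
other lines. For a vertex $v$ and an atom $a$, let $\varphi_v(a)$ be
the number of thin lines at $v$ that contain~$a$. By~\eqref{eq:zero}
and Step~1, the sum $\sigma_v=\sum_{a\in x}\varphi_v(a)$ is the same
for all $x$ disjoint from~$v$. It is at most the number of thin lines
at~$v$. Call $v$ \emph{full} if equality holds. This means that every
line at $v$ meets every vertex disjoint from~$v$.

\smallskip\noindent\emph{Step 2: Some vertex is full.}
Choose pairwise disjoint vertices $v_1,\dots,v_{d+1}$, and let $Y$ be
their union. Consider the functions $\varphi$ on the atoms outside $Y$
for which $\sum_{a\in x}\varphi(a)$ is the same for all $x$
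avoiding~$Y$. Such a function agrees on the two atoms swapped by an
exchange that avoids~$Y$. By (M2), it is determined by its values on
the $d$ atoms of one vertex. So these functions form a space of
dimension at most~$d$.

Hence, after renumbering, there is a linear combination $\psi$ of
$\varphi_{v_1},\dots,\varphi_{v_d}$ that agrees outside $Y$ with
$\varphi_v$, where $v=v_{d+1}$. The sum $\sum_{a\in x}\psi(a)$ is the
same for all $x$ disjoint from $v_1,\dots,v_d$. Evaluating it at a
vertex avoiding $Y$ shows that it equals~$\sigma_v$. For $b\in v$
choose $a\in L(v,b)\setminus Y$. Comparing $x=v$ with $x=v-b+a$ gives
$\psi(b)=\psi(a)=\varphi_v(a)$. This is nonnegative, and it is at least
$1$ if $L(v,b)$ is thin. So $\sigma_v=\sum_{b\in v}\psi(b)$ is at least
the number of thin lines at $v$, and $v$ is full.

\smallskip\noindent\emph{Step 3: Every vertex is full.}
A line at a full vertex meets $n-\rho$ vertices, so it has at least
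$(1-\eps)n/s$ atoms. Every color of pairs with one common atom occurs
at the full vertex. By~\eqref{eq:g}, all lines therefore have at least
$(1-\eps)n/s$ atoms; here we use $d\le\eps n/s$.

Let $(S,L)$ be thin. For $a\in L$, the sets of vertices that contain
$a$ and avoid $S$ are pairwise disjoint and have size $\approx s$. So
$L$ meets at least $(1-\eps)n$ vertices. Hence, for every $v$, some
vertex disjoint from $v$ meets all thin lines at $v$, and $v$ is full.

Finally, let $x$ be disjoint from $S$ and take $b\in L$. Either
$b\in x$, or $x$ is disjoint from the full vertex $S+b$. In both cases
$x$ meets~$L$.
\end{proof}

\begin{claim}\label{cl:product}
Every exchange is good. The atoms can be partitioned into blocks
$M_1,\dots,M_r$ of size greater than $1/(4dp)$ so that, for some
$k_1,\dots,k_r\ge1$, the vertices are exactly the sets that have $k_q$
atoms in $M_q$ for each~$q$.
\end{claim}

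\begin{proof}
Let $(S,L)$ be a line, and let $S'$ be disjoint from $S$ with
$a\in L\cap\Lambda(S')$. Claim~\ref{cl:const}, applied to the vertices
$S'+a'$, gives $\Lambda(S')\setminus S\subseteq L$. By symmetry,
$\Lambda(S)\setminus S'\subseteq\Lambda(S')$. Hence
$\Lambda(S)\setminus S'\subseteq L$. Such an $S'$ exists for each
$a\in L$, and every line has more than $d$ atoms. So $\Lambda(S)=L$,
which means that every exchange is good. We have also shown that
\begin{equation}\label{eq:parallel}
\Lambda(S)\setminus S'=\Lambda(S')\setminus S\qquad
\text{if $S\cap S'=\emptyset$ and $\Lambda(S)\cap\Lambda(S')\ne\emptyset$.}
\end{equation}

Write $a\sim a'$ if some link contains both atoms. We show that
\begin{equation}\label{eq:closed}
a\in\Lambda(S),\quad a\sim a',\quad a'\notin S
\qquad\Longrightarrow\qquad a'\in\Lambda(S).
\end{equation}
Let $a\ne a'$ lie in $\Lambda(S')$. Choose a vertex $S''+a$ with $S''$
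disjoint from $S\cup S'\cup\{a'\}$. Two applications
of~\eqref{eq:parallel} give $a'\in\Lambda(S'')$ and then
$a'\in\Lambda(S)$.

If $a\sim a'\sim a''$ are distinct, choose a vertex $S+a$ avoiding $a'$
and $a''$. Using~\eqref{eq:closed} twice gives $a\sim a''$. So $\sim$
is an equivalence relation, and we take its classes as the blocks.
Exchanges preserve the number of atoms in each block, and $G$ is
connected, so these numbers are constants~$k_q$.
By~\eqref{eq:closed}, replacing an atom of a vertex by a new atom of
the same block gives a vertex. So all sets with these numbers occur.
\end{proof}

\subsection{The colors}

It remains to determine the colors.

\begin{claim}\label{cl:profile}
The color $c(u,v)$ depends only on the numbers $|u\cap v\cap M_q|$.
\end{claim}

\begin{proof}
Let $u_1\cap v=u_2\cap v=S$. Choose $u^*$ uniformly among the vertices
that contain $S$ and whose other atoms avoid $u_1\cup u_2\cup v$. Turn
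$u_1$ into $u^*$ by replacing the atoms of $u_1\setminus S$ one at a
time, matching old and new atoms at random within each block. Given the
earlier steps, each new atom is uniform among all but at most $4d$
atoms of its block. All exchanges are good, and $W$ drops the old atom
with probability at least~$\alpha$. So by Claim~\ref{cl:keep}, each
step changes the color to $v$ with probability at most
$2\eps/\alpha$. The same holds for $u_2$. Hence some $u^*$ has
$c(u_1,v)=c(u^*,v)=c(u_2,v)$.

The same statement holds with the two arguments of $c$ swapped. If
$u\cap v=u'\cap v'=S$, choose $w$ with $w\cap v=w\cap v'=S$. Then
$c(u,v)=c(w,v)=c(w,v')=c(u',v')$. Thus $c(u,v)=\chi(u\cap v)$ for some
function~$\chi$.

Next we pass to complements, as Eberhard~\cite{Ebe} does for set
association schemes. Let $u\cap v=S$. There are vertices $w$ that are
far from $v$ and have $|w\cap u|=d-|S|$, and each of them has
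$w\cap u=u\setminus S$. By coherence, $\chi(S)$ therefore determines
$\chi(u\setminus S)$, and vice versa.

Now let $a\in S$ and let $a'\notin S$ be in the same block. Choose a
vertex $u\supseteq S$ with $a'\notin u$. The complement of $S$ in $u$
equals the complement of $S-a+a'$ in $u-a+a'$. Hence
$\chi(S)=\chi(S-a+a')$. Such replacements connect all sets that have
the same number of atoms in each block.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Color $i$ is connected, so it contains exchanges in every block. By
Claim~\ref{cl:profile} it consists of all exchanges. Let $m_q=|M_q|$
and let $(u,u')$ be an exchange in~$M_q$. Then $u$ and $u'$ have
$m_q-2$ common neighbors in color~$i$. The number of $v$ with
$|u\cap v|-|u'\cap v|=1$ is $n\,k_q(m_q-k_q)/(m_q(m_q-1))$. Both counts
are invariant, and $k_q\le d<m_q/2$. So all $m_q$ are equal to some
$m$, and all $k_q$ are equal to some~$k$. Thus the vertices are the
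$r$-tuples of $k$-subsets of an $m$-set, and the sequence of
intersection sizes determines the color.

Finally we show that $c(u,v)$ determines the multiset of the numbers
$e_q=|(u\setminus v)\cap M_q|$. We use induction on the invariant
$|u\setminus v|=\sum_qe_q$. The number of exchanges $(u,w)$ with
$|w\setminus v|=|u\setminus v|-1$ is $\sum_qe_q^2$, so this sum is
invariant. Let $(u,v)$ and $(u',v')$ have the same non-diagonal color.
By coherence there are such exchanges $(u,w)$ and $(u',w')$ with
$c(w,v)=c(w',v')$. By induction, the multisets of $(u,v)$ and $(u',v')$
arise from a common multiset by adding $1$ to one entry. The sum of
squares determines the value of that entry, so the two multisets are
equal. Hence $X$ is a Cameron sandwich.
\end{proof}

\section{The number of non-fixed vertices}\label{sec:fixed}

In this section we apply Theorem~\ref{th:main} to automorphisms. Let
$C$ be the constant from that theorem.

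\begin{theorem}\label{th:motion}
If a PCC is not a Cameron sandwich, then each of its nontrivial
automorphisms moves more than $n/\ell^C\ge n/(1+\log n)^C$ vertices.
\end{theorem}

\begin{proof}
The cycles of a nontrivial automorphism form a non-discrete stable
coloring. Its unresolved vertices are exactly the moved vertices.
\end{proof}

For these PCCs the two problems of the introduction become trivial for
almost linear $k$, and every choice of vertices works.

\begin{corollary}
Let $X$ be a PCC that is not a Cameron sandwich.
\begin{enumerate}
\item If $k\le n/\ell^C$, then every set of $n-k$ vertices is a fixing
set, and its individualization leads to a discrete stable coloring.
\item $X$ has a fixing set of size at most $1+\ell^C\ln|\Aut(X)|$.
\end{enumerate}
\end{corollary}

\begin{proof}
In part~1 at most $k$ vertices remain unresolved or can be moved, so
Theorems~\ref{th:main} and~\ref{th:motion} apply. For part~2, choose
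$t=\lceil\ell^C\ln|\Aut(X)|\rceil$ vertices independently at random. A
given nontrivial automorphism fixes all of them with probability at
most $(1-\ell^{-C})^t\le1/|\Aut(X)|$. There are fewer than $|\Aut(X)|$
such automorphisms, so some choice is a fixing set.
\end{proof}

\end{document}
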